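\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Enumeration of regular graphs beyond the Erd\H{o}s-Sachs bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A $d$-regular graph on $n$ vertices has girth at most
$(2+o(1))\log_{d-1}n$, by the Moore bound. Greedy and random
constructions reach girth $(1-o(1))\log_{d-1}n$ (Erd\H{o}s and Sachs
\cite{ES}, Linial and Simkin \cite{LS}), while the constructions known
to improve on the constant $1$ are algebraic (Lubotzky, Phillips and
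Sarnak \cite{LPS}, Margulis \cite{M}). In this paper, we prove that $1$
is the exact constant at which regular graphs of large girth cease to be
abundant. Beyond it, they make up a fraction $n^{-\Omega(n)}$ of all
regular graphs, and we give an explicit bound for the exponent.

Fix $d\ge3$, and let $q=d-1$. Let $N_d(n)$ be the number of simple
$d$-regular graphs with vertex set $[n]=\{1,\dots,n\}$. If $dn$ is even,
then (Bender and Canfield \cite{BC}, Bollob\'as \cite{B})
\begin{equation} \label{all}
N_d(n) = n^{dn/2}e^{O(n)} .
\end{equation}
Let $N_d(n,c)$ be the number of these graphs whose girth is at least
$c\log_qn$. McKay, Wormald and Wysocka \cite{MWW} found an asymptotic
formula for $N_d(n,c)$ when $c<1/2$. Linial and Simkin
\cite[Theorem 1.2]{LS} proved that, for large even $n$,
\begin{equation} \label{below}
N_d(n,c) = n^{dn/2}e^{O(n)} \qquad\text{if $c<1$.}
\end{equation}
On the other hand, $N_d(n,c)=0$ if $c>2$ and $n$ is large. This leaves
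open the question of where, between $1$ and $2$, the estimate
\eqref{below} breaks down.

For $c>1$, let $\mu_c=q^{(c+1)/2c}$, so that $\sqrt q<\mu_c<q$, and
define the positive number
$$
I_d(c) = c\int_{\mu_c}^q \log_q(\mu/\mu_c)\,d\mu
= \frac{(c-1)q}{2} - \frac{c\,(q-\mu_c)}{\log q} .
$$

\begin{theorem} \label{main}
If $d\ge3$ and $c>1$, then as $n\to\infty$,
$$
N_d(n,c) \le n^{(d/2-I_d(c)+o(1))n} .
$$
In particular, the estimate \eqref{below} fails for every $c>1$.
\end{theorem}

For large $d$ and $1<c\le2$, the exponent is
$$
\frac d2 - I_d(c) = \bigl( 2-c+O(1/\log d) \bigr) \frac d2 .
$$
To leading order in $d$, it falls linearly from its largest possible
value, at the Erd\H{o}s-Sachs bound, to zero, at the Moore bound. In
Section~5, we deduce that no random construction of nearly maximal
entropy can improve on the constant $1$, and that a random regular graph
is at linear edit distance from every graph counted by $N_d(n,c)$. We do
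not claim that $I_d(c)$ is optimal: it is not even known for which $c>1$
such graphs exist.

The proof proceeds by deleting edges one at a time. If $ab$ is a deleted
edge, there is no short path from $a$ to $b$ in the remaining graph. The
large eigenvalues nevertheless contribute positively to the number of
such paths, so the rest of the spectrum must cancel their contribution.
When $c>1$, few pairs of vertices exhibit a cancellation of this size,
and hence there are few ways to put the edge back.

When the girth is fixed and the degree is a power of $n$, an analogous
drop in the number of graphs is known (Kleitman and Winston \cite{KW},
Kohayakawa, Kreuter and Steger \cite{KKS}, Morris and Saxton \cite{MS}).
We share with these papers the idea of using part of a graph to confine
its other edges to a short list, but their arguments require the degree
to be large in comparison with the girth. For fixed $d$, we know of no
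earlier proof that $N_d(n,c)/N_d(n)$ decays faster than exponentially
for any $c<2$.

\section{Green functions}

Fix $c>1$ and $0<\kappa<1/(6c)$. We take $n$ to be large. The letter $C$,
and the constants implied by the $O$ notation, depend only on $d$, $c$
and $\kappa$, unless we say otherwise. Let $\ell$ be the largest odd
integer such that $\ell+2\le c\log_qn$. Call a graph $H$ on $[n]$
\emph{admissible} if its degrees are at most $d$ and it has no cycle of
length less than $\ell+2$.

We complete an admissible graph $H$ to a $d$-regular graph $\widehat H$
by joining each vertex $v$ to the roots of $d-\deg(v)$ new infinite
rooted trees, in which every vertex has $q$ children. (For this device,
see Colin de Verdi\`ere and Truc \cite{CT} and Bauerschmidt, Huang and
Yau \cite{BHY}.) The adjacency operator $A_H$ of $\widehat H$, acting on
square-summable functions, is self-adjoint of norm at most $d$.

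Let $\rho=2\sqrt q$. For $\lambda\in\C\setminus[-\rho,\rho]$, define
$z=z(\lambda)$ by
$$
\lambda = z+q/z , \qquad |z|>\sqrt q .
$$
This function is holomorphic and odd, and $z(d)=q$. The level curves of
$|z|$ are ellipses with foci $\pm\rho$, so $|z(x+iy)|\ge|z(x)|$ if
$|x|>\rho$. The rooted tree has spectrum $[-\rho,\rho]$, and the diagonal
entry of its resolvent at the root is $1/z$.

Let $B_H$ be the adjacency matrix of $H$, and let $D_H$ be its diagonal
matrix of degrees. The matrix
$$
M_H(\lambda) = z - B_H + (D_H-1)/z
$$
is, up to a scalar, the one which occurs in the Ihara-Bass formula
\cite{Ba}.

\begin{proposition} \label{schur}
The compression of $(\lambda-A_H)^{-1}$ to $\C^{[n]}$ is
$M_H(\lambda)^{-1}$. The spectrum of $A_H$ outside $[-\rho,\rho]$ consists
of at most $2n$ eigenvalues, which are the zeros of $\det M_H$, counted
with multiplicity.
\end{proposition}
\begin{proof}
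The Schur complement of $\lambda-A_H$ with respect to the attached trees
is
$$
\lambda-B_H-(d-D_H)/z=M_H(\lambda) .
$$
This proves the first statement. It also shows that $\lambda-A_H$ is
invertible exactly when $M_H(\lambda)$ is, and that their kernels are
isomorphic. Since $A_H$ is self-adjoint, the poles of $M_H^{-1}$ are
simple, so the order of vanishing of $\det M_H$ equals the dimension of
the kernel. Finally, $z^n\det M_H$ is a monic polynomial in $z$ of degree
$2n$.
\end{proof}

Denote these eigenvalues by $\lambda_j$, let $z_j=z(\lambda_j)$, and
choose real orthonormal eigenfunctions $f_j$. For an edge $e=ab$ of $H$,
let
$$
w_j(e) = \frac{(z_jf_j(a)-f_j(b))\,(z_jf_j(b)-f_j(a))}{(z_j-1/z_j)^2} .
$$

\begin{proposition} \label{sumrule}
$\displaystyle \sum_{e\in H} w_j(e) = \frac{z_j(z_j^2-q)}{2(z_j^2-1)}$.
\end{proposition}
\begin{proof}
If $b$ lies in an attached tree and $a$ is its neighbour in the direction
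of $H$, then $f_j(b)=f_j(a)/z_j$. We may therefore extend the sum to all
edges of $\widehat H$. The sum of the numerators is then
$$
(z_j^2+1)\frac{\lambda_j}{2} - dz_j
= \frac{(z_j^2-1)(z_j^2-q)}{2z_j} . \qedhere
$$
\end{proof}

The next statement is a spectral counterpart of the Moore bound for
irregular graphs (Alon, Hoory and Linial \cite{AHL}).

\begin{proposition} \label{top}
If $H$ has average degree $\mu+1$, where $\mu>\sqrt q$, then $z_j\ge\mu$
for some $j$.
\end{proposition}
\begin{proof}
Otherwise, $\lambda=\mu+q/\mu$ lies above the spectrum of $A_H$, and
$M_H(\lambda)$ is positive definite by Proposition \ref{schur}. But the
sum of its entries is $n(\mu-(\mu+1)+1)=0$.
\end{proof}

We now bring in the girth. Given an edge $e=ab$ of $H$, let $\nu$ be the
spectral measure of $A_H$ compressed to $\C^{\{a,b\}}$, and let
$$
\Gamma(\lambda) = \int\frac{d\nu(x)}{\lambda-x}
$$
be the corresponding $2\times2$ block of $M_H(\lambda)^{-1}$. Outside
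$[-\rho,\rho]$, the measure $\nu$ is the sum of the masses $v_jv_j^t$ at
the points $\lambda_j$, where $v_j=(f_j(a),f_j(b))^t$. Let $\nu_0$ and
$\Gamma_0$ be the same objects for an edge of the $d$-regular tree. The
measure $\nu_0$ is supported in $[-\rho,\rho]$, and a Schur complement
gives
$$
\Gamma_0 = (z-\sigma)^{-1} , \qquad
\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix} .
$$

The function $T_k(\lambda)=z^k+(q/z)^k$ is a rescaled Chebyshev
polynomial of degree $k$, and $|T_k|\le2q^{k/2}$ on $[-\rho,\rho]$. We
abbreviate $T_\ell$ to $T$.

\begin{proposition} \label{moments}
We have $\int|T|\,d\tr\nu\le Cq^{\ell/2}$, and
\begin{equation} \label{pade}
T(\lambda)\bigl(\Gamma(\lambda)-\Gamma_0(\lambda)\bigr)
= \int\frac{T(x)\,d(\nu-\nu_0)(x)}{\lambda-x} .
\end{equation}
\end{proposition}
\begin{proof}
Since $\widehat H$ has no cycle of length at most $\ell+1$, its walks of
length at most $\ell$ with ends in $\{a,b\}$ correspond bijectively to
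such walks in its universal cover. Thus $\nu-\nu_0$ annihilates
polynomials of degree at most $\ell$. Applying this to
$(T(\lambda)-T(x))/(\lambda-x)$ gives \eqref{pade}.

Applying it to $T_{\ell-1}$ shows that the integral of $T_{\ell-1}$
against $\tr\nu$ over the set $|x|>\rho$ is at most $8q^{(\ell-1)/2}$.
As $\ell-1$ is even, we have $|T|\le2qT_{\ell-1}$ for $\rho<|x|\le d$,
and the first statement follows.
\end{proof}

\section{Calculation of the effect of deleting an edge}

We begin by isolating the part of $T$ which comes from the large
eigenvalues. Let
$$
\eps=q^{-\kappa\ell} , \qquad R=q^{(1/2+3\kappa)\ell} .
$$
Note that $\eps$ has order $n^{-c\kappa}$. Define $\rho<\rho_1<\rho_2<d$
by $z(\rho_i)=q^{1/2+i\kappa}$, and let
$\Omega=\{x\in\R\mid\rho_1\le|x|\le d+1\}$. Consider the odd function
$$
\psi = R\,h(T/R) , \qquad h(u)=\frac{u^{2K+1}}{1+u^{2K}} ,
$$
on the real line. It is positive and increasing on $[\rho,\infty)$. Since
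$|T|\le2\eps R$ on $[-\rho_2,\rho_2]$, we may fix the positive integer
$K$, independently of $n$, so that
\begin{equation} \label{small}
|\psi|\le n^{-3} \quad\text{on $[-\rho_2,\rho_2]$.}
\end{equation}
We have $|u-h(u)|\le1$ and $|u^kh^{(k)}(u)|\le C_k|h(u)|$ for real $u$,
and $|T^{(k)}|\le C_k\ell^k|T|$ on $\Omega$. Hence
\begin{align}
|T-\psi| &\le R &&\text{on $\R$,} \label{rest} \\
|\psi^{(k)}| &\le C_k\ell^k|\psi| &&\text{on $\Omega$.} \label{slow}
\end{align}

Let $\varphi$ be the continuous even function which vanishes on
$[-\rho,\rho]$ and satisfies
$$
2(1-z^{-2})\varphi'=\psi
$$
elsewhere. Then $0\le\varphi\le C|\psi|$ on $[-d-1,d+1]$. For an
admissible graph $H$ and an edge $e=ab$ of $H$, define
\begin{align*}
\Phi(H) &= \sum_j\varphi(\lambda_j) , &
\Psi(H) &= \sum_j|\psi(\lambda_j)| , \\
s(e) &= \sum_j\psi(\lambda_j)\,w_j(e) , &
E(e) &= \sum_j|\psi(\lambda_j)|\,(f_j(a)^2+f_j(b)^2) .
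\end{align*}
The number $s(e)$ governs both the decrease in $\Phi$ when $e$ is
deleted, and the trace which $e$ leaves in the graph $H-e$.

\begin{theorem} \label{delete}
\begin{align*}
\psi(A_{H-e})_{ab} &= s(e) + O\bigl(\sqrt\eps\,E(e)+n^{-2}\bigr) , \\
\Phi(H)-\Phi(H-e) &= s(e) + O\bigl(\sqrt\eps\,E(e)+n^{-2}\bigr) .
\end{align*}
\end{theorem}

We first prove a local version of the theorem. Fix $\delta>0$, an integer
$r\ge2$, and a closed interval $J$ of length $\delta$ whose
$\delta$-neighbourhood $J'$ lies in $\Omega$. In the following lemma and
its proof, implied constants may also depend on $\delta$ and $r$.

\begin{lemma} \label{local}
There is a constant $L$, independent of $\delta$ and $r$, such that every
smooth function $\theta$ supported in $J$ satisfies
\begin{align*}
\theta(A_{H-e})_{ab} &= \sum_j\theta(\lambda_j)\,w_j(e) + O(\Delta) , \\
\tr\theta(A_H)-\tr\theta(A_{H-e})
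&= \sum_j2(1-z_j^{-2})\,\theta'(\lambda_j)\,w_j(e) + O(\Delta) ,
\end{align*}
where
$\Delta=\|\theta\|_{C^{r+2}}\bigl(\eps e^{L\delta\ell}\tr\nu(J')
+n\eps^{r/2}\bigr)$.
\end{lemma}
\begin{proof}
We use the formula of Helffer and Sj\"ostrand \cite{HS}. Write
$\lambda=x+iy$, let $Q$ be the rectangle where $x\in J$ and
$|y|\le\delta$, and let $Q^*$ be the part of $Q$ where $|y|\ge\sqrt\eps$.
Choose a smooth function $\chi$, supported in $[-1,1]$ and equal to $1$
near $0$, and let
$$
\tilde\theta(x+iy) = \chi(y/\delta)\sum_{k=0}^r\theta^{(k)}(x)
\frac{(iy)^k}{k!} .
$$
The same construction applied to $\theta'$ gives $\p_x\tilde\theta$. Both
$\pbar\tilde\theta$ and $\pbar\p_x\tilde\theta$ are
$O(\|\theta\|_{C^{r+2}}|y|^r)$. Suppose that $g$ is meromorphic near $Q$,
that its poles are real and simple, and that $g=O(n/|y|)$ on $Q$. The
Cauchy-Pompeiu formula, with the strip $|y|<\sqrt\eps$ omitted from the
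integral, gives
\begin{equation} \label{hs}
-\frac1\pi\int_{Q^*}\pbar\tilde\theta\cdot g\,dx\,dy
= \sum_{x\in J}\theta(x)\Res_xg + O(\Delta) .
\end{equation}
This also holds with $\theta'$ in place of $\theta$, and the same
$\Delta$.

By \eqref{pade}, we may write $\Gamma=\Gamma_0+X_0+X_1$, where
$$
X_0 = \frac1{T(\lambda)}\int_{\R\setminus J'}
\frac{T(u)\,d(\nu-\nu_0)(u)}{\lambda-u} , \qquad
X_1 = \sum_{\lambda_j\in J'}\frac{T(\lambda_j)}{T(\lambda)}\,
\frac{v_jv_j^t}{\lambda-\lambda_j} .
$$
On $Q$, we have $|T(\lambda)|\ge|z(x)|^\ell/2\ge q^{\ell/2}/2\eps$. By
Proposition \ref{moments}, $X_0$ is holomorphic near $Q$, and
$$
X_0=O(\eps) , \qquad X_1=O(\eps/|y|) .
$$
Since $\log|z|$ is Lipschitz on $\Omega$, we also have
$X_1=O(e^{L\delta\ell}\tr\nu(J')/|y|)$ for a suitable $L$.

Let $F(\lambda,X)$ be a function of $\lambda$ and of a $2\times2$ matrix
$X$ which is independent of $n$ and holomorphic near the compact set
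$\{(\lambda,\Gamma_0(\lambda))\mid\lambda\in Q\}$. Denote its derivative
with respect to $X$ at $(\lambda,\Gamma_0(\lambda))$ by $DF_\lambda$. On
$Q^*$, we have $\Gamma-\Gamma_0=O(\sqrt\eps)$, and Taylor's theorem gives
$$
F(\lambda,\Gamma) = F(\lambda,\Gamma_0+X_0) + DF_\lambda(X_1)
+ O\bigl(\eps e^{L\delta\ell}\tr\nu(J')/y^2\bigr) .
$$
The first term is holomorphic and bounded on all of $Q$. The second is
$O(1/|y|)$, and its poles are those of $X_1$. Applying \eqref{hs} to
these two terms, and integrating the third using $r\ge2$, we obtain
\begin{equation} \label{linear}
-\frac1\pi\int_{Q^*}\pbar\tilde\theta\cdot F(\lambda,\Gamma)\,dx\,dy
= \sum_j\theta(\lambda_j)\,DF_{\lambda_j}(v_jv_j^t) + O(\Delta) ,
\end{equation}
and likewise for $\theta'$.

The matrix $M_H-M_{H-e}$ vanishes outside the block $\{a,b\}$, where it
equals $V=1/z-\sigma$. Therefore, the corresponding block of
$M_{H-e}^{-1}$ is $(\Gamma^{-1}-V)^{-1}$, and
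$$
\det M_{H-e}/\det M_H=\det(1-V\Gamma) .
$$
We will use the identities
$$
\Gamma_0^{-1}-V=z-1/z , \qquad V=-\sigma(z-\sigma)/z , \qquad
\det(1-V\Gamma_0)=1-z^{-2} .
$$

First, take $F(\lambda,X)=\bigl((X^{-1}-V)^{-1}\bigr)_{ab}$. Then
$$
DF_\lambda(Y)=\frac{\bigl((z-\sigma)Y(z-\sigma)\bigr)_{ab}}{(z-1/z)^2} ,
\qquad DF_{\lambda_j}(v_jv_j^t)=w_j(e) .
$$
The function $F(\lambda,\Gamma)$ is the entry of $(\lambda-A_{H-e})^{-1}$
at $(a,b)$, so by \eqref{hs}, the left-hand side of \eqref{linear} equals
$\theta(A_{H-e})_{ab}+O(\Delta)$. This proves the first formula.

Next, take $F(\lambda,X)=\log\bigl(\det(1-VX)/(1-z^{-2})\bigr)$, with the
branch which vanishes at $X=\Gamma_0$. Then
$$
DF_\lambda(Y) = -\tr\bigl((1-V\Gamma_0)^{-1}VY\bigr)
= \frac{\tr\bigl(\sigma(z-\sigma)Y(z-\sigma)\bigr)}{z^2-1} ,
$$
so that $DF_{\lambda_j}(v_jv_j^t)=2(1-z_j^{-2})w_j(e)$. Let $g$ be the
logarithmic derivative, with respect to $\lambda$, of
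$$
\frac{\det M_{H-e}}{(1-z^{-2})\det M_H} .
$$
By Proposition \ref{schur}, this quotient is a rational function of $z$
with $O(n)$ zeros and poles, each of which is real or lies in the disc
$|z|\le\sqrt q$. Since $|\operatorname{Im}z|\ge|y|$ and
$|z|\ge q^{1/2+\kappa}$ on $Q$, we have $g=O(n/|y|)$ there. Thus
\eqref{hs} applies, and gives
$$
\tr\theta(A_H)-\tr\theta(A_{H-e})
= \frac1\pi\int_{Q^*}\pbar\tilde\theta\cdot g\,dx\,dy + O(\Delta) .
$$
On $Q^*$, the function $g$ is the derivative of
$F(\lambda,\Gamma(\lambda))$ with respect to $x$. We integrate by parts
along each horizontal line, which produces no boundary terms, and apply
\eqref{linear} to $\theta'$. This proves the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{delete}]
By \eqref{slow}, there is a constant $L'$, independent of $\delta$, such
that $|\psi|$ varies by a factor of at most $e^{L'\delta\ell}$ on any
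interval of length $3\delta$ in $\Omega$. Fix $\delta$ so small that
$e^{(L+L')\delta\ell}\le\eps^{-1/4}$ and
$2\delta<\min(1,\rho_2-\rho_1)$. Since $|\psi|\le n^C$ on $\Omega$, we
may fix $r$ so large that $n\eps^{r/2}|\psi|\le n^{-3}$ on $\Omega$.
Neither choice depends on $n$.

Choose finitely many smooth functions $\omega_i$, independent of $n$,
whose sum $\omega$ equals $1$ near the set $\rho_2\le|x|\le d$, and such
that $\omega_i$ is supported in an interval $J_i$ of length $\delta$
meeting this set. By \eqref{slow}, the $C^{r+2}$ norms of $\omega_i\psi$
and $\omega_i\varphi$ are $O(\ell^{r+2}\max_{J_i}|\psi|)$. Moreover,
$$
\max_{J_i}|\psi|\cdot\tr\nu(J_i') \le e^{L'\delta\ell}E(e) .
$$
For either of these functions, we therefore have
$$
\Delta = O\bigl(\ell^{r+2}(\eps^{3/4}E(e)+n^{-3})\bigr)
= O\bigl(\sqrt\eps\,E(e)+n^{-2}\bigr) .
$$
We apply the first formula of Lemma \ref{local} to $\omega_i\psi$ and the
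second to $\omega_i\varphi$, and sum over $i$.

It remains to remove the factor $\omega$. By \eqref{small}, the functions
$(1-\omega)\psi$ and $(1-\omega)\varphi$ are $O(n^{-3})$ on $[-d,d]$, and
so is the derivative of the latter for $\rho<|x|\le d$. There are at most
$2n$ eigenvalues outside $[-\rho,\rho]$ for each of the two graphs, and
$w_j(e)=O(1)$, so these functions contribute $O(n^{-2})$ to each side.
\end{proof}

\section{Calculation of the exponent}

In this section, we prove Theorem \ref{main}. It is not enough to find
one sequence of deletions which is cheap to reverse, since recording the
order of the deletions would cost more than we save. The following
proposition supplies many such sequences.

\begin{proposition} \label{choose}
Let $H$ be an admissible graph of average degree $\mu+1$, where
$\mu\ge\mu_c$. Then $1\le\Phi(H)\le n^C$, and there is a probability
distribution $P_H$ on the edges of $H$ such that every edge $e=ab$ in its
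support satisfies
\begin{gather}
P_H(e) \le C\,\frac{\Phi(H)-\Phi(H-e)}{\Phi(H)} , \label{spread} \\
\bigl|(T-\psi)(A_{H-e})_{ab}\bigr| \ge \frac{\mu^\ell}{Cn} . \label{visible}
\end{gather}
\end{proposition}
\begin{proof}
Write $\Psi=\Psi(H)$. By Proposition \ref{top}, some $z_j$ is at least
$\mu$, and by the choice of $\kappa$, we have $\mu_c>q^{1/2+3\kappa}$.
Since $\psi\ge T/2$ wherever $T\ge R$, it follows that
\begin{equation} \label{size}
\Psi\ge\mu^\ell/2 , \qquad 1\le R/C\le\Phi(H)\le C\Psi\le n^C .
\end{equation}

The numbers $\psi(\lambda_j)$ and $z_j$ have the same sign. By Proposition
\ref{sumrule},
$$
\sum_{e\in H}s(e) = \sum_j|\psi(\lambda_j)|\,
\frac{|z_j|(z_j^2-q)}{2(z_j^2-1)} \ge \gamma\Psi
$$
for a constant $\gamma>0$. Indeed, the fraction is bounded below when
$|\lambda_j|\ge\rho_2$, while the other eigenvalues contribute
$O(n^{-2})$ to $\Psi$, by \eqref{small}. We also have
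$\sum_eE(e)\le d\Psi$.

Let $S$ be the set of edges such that
$$
s(e)\ge\frac{\gamma}{4d}\,E(e) \qquad\text{and}\qquad
s(e)\ge\frac{\gamma}{2dn}\,\Psi .
$$
The sum of $s(e)$ over the other edges is at most $\gamma\Psi/2$, so its
sum over $S$ is at least $\gamma\Psi/2$. Let $P_H$ be the distribution on
$S$ which is proportional to $s$. If $e\in S$, the error terms in Theorem
\ref{delete} are at most $s(e)/2$ for large $n$. Thus
$$
P_H(e)\le\frac{2s(e)}{\gamma\Psi}
\le\frac{4(\Phi(H)-\Phi(H-e))}{\gamma\Psi} , \qquad
\psi(A_{H-e})_{ab}\ge\frac{\gamma}{4dn}\,\Psi .
$$
Together with \eqref{size}, the first inequality gives \eqref{spread}.

The distance from $a$ to $b$ in the completion of $H-e$ exceeds $\ell$, so
$T(A_{H-e})_{ab}=0$. The second inequality therefore gives
\eqref{visible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=\lfloor(q-\mu_c)n/2\rfloor$ and $\mu_i=q-2i/n$. A \emph{history}
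is a sequence of graphs $H_0,\dots,H_t$ such that $H_0$ is counted by
$N_d(n,c)$, and $H_{i+1}=H_i-e_i$ for an edge $e_i$ in the support of
$P_{H_i}$. The graph $H_i$ is admissible and has average degree
$\mu_i+1\ge\mu_c+1$, so Proposition \ref{choose} applies to it. We count
histories in two ways.

Fix $H_0$, and choose each $e_i$ at random according to $P_{H_i}$. By
\eqref{spread} and the inequality $1-u\le-\log u$, every history satisfies
$$
\sum_{i=0}^{t-1}P_{H_i}(e_i) \le C\log\frac{\Phi(H_0)}{\Phi(H_t)}
\le C\log n .
$$
By the inequality of arithmetic and geometric means, its probability is at
most $(C\log n/t)^t$. Since $t$ has order $n$, the total number of
histories is at least
\begin{equation} \label{forward}
N_d(n,c)\,n^t\,e^{-O(n\log\log n)} .
\end{equation}

We now read the history backwards. The graph $H_t$ has $m=dn/2-t\ge n$
edges, so there are at most $\binom{n^2}{m}\le(en)^m$ choices for it.
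Suppose that $H_{i+1}$ is given. By \eqref{rest}, the operator
$(T-\psi)(A_{H_{i+1}})$ has norm at most $R$, and hence
$$
\sum_{a,b\in[n]}\bigl|(T-\psi)(A_{H_{i+1}})_{ab}\bigr|^2\le nR^2 .
$$
By \eqref{visible}, there are at most $Cn^3R^2\mu_i^{-2\ell}$ choices for
$e_i$. Comparing the resulting bound with \eqref{forward}, we obtain
$$
N_d(n,c) \le n^{dn/2}\,e^{O(n\log\log n)}
\prod_{i=0}^{t-1}\frac{nR^2}{\mu_i^{2\ell}} .
$$
Since $\ell=c\log_qn+O(1)$ and $2c\log_q\mu_c=c+1$, we have
$$
\log_n\frac{nR^2}{\mu_i^{2\ell}}
= 6c\kappa-2c\log_q(\mu_i/\mu_c)+O(1/\log n) .
$$
The points $\mu_i$ subdivide $[\mu_c,q]$ with spacing $2/n$, so the sum of
these logarithms is at most $(3cd\kappa-I_d(c)+o(1))n$. As $\kappa$ may be
taken arbitrarily small, the theorem follows.
\end{proof}

\section{Random graphs and coverings}

Theorem \ref{main} restricts the ways in which randomness can be used to
construct graphs of large girth. In the next statement, $c>1$ and $\eta>0$
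are fixed, $dn$ is even, and $\mathcal G$ denotes the set of graphs
counted by $N_d(n,c)$.

\begin{proposition}
\hfill
\begin{enumerate}
\item A probability distribution on $d$-regular graphs on $[n]$ whose
entropy is $(d/2-o(1))n\log n$ gives probability $o(1)$ to $\mathcal G$.
\item With probability tending to $1$, a uniformly random $d$-regular
graph on $[n]$ has at least $(I_d(c)-\eta)n$ edges outside each member of
$\mathcal G$.
\item If $np\le n^{2I_d(c)/d-\eta}$, then with probability tending to $1$,
the binomial random graph $G(n,p)$ contains no member of $\mathcal G$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $\mathcal G$ has probability $\alpha>0$, the entropy is at most
$$
\log2+\alpha\log N_d(n,c)+(1-\alpha)\log N_d(n)
\le \bigl(d/2-\alpha I_d(c)+o(1)\bigr)n\log n ,
$$
which proves (1).

A $d$-regular graph with $k$ edges outside a given member of $\mathcal G$
is obtained from it by deleting $k$ edges and pairing their $2k$ ends
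anew. There are at most $2^{dn/2}(2k)^k\le n^ke^{O(n)}$ ways to do this.
Summing over $k<(I_d(c)-\eta)n$ and over $\mathcal G$, and dividing by
\eqref{all}, we obtain (2).

In (3), the expected number of members of $\mathcal G$ contained in
$G(n,p)$ is $N_d(n,c)p^{dn/2}$, which tends to $0$.
\end{proof}

In the other direction, coverings of the algebraic examples show that
graphs beyond the Erd\H{o}s-Sachs bound can still be numerous.

\begin{proposition}
Let $q$ be a prime congruent to $1$ modulo $4$, and let $1<c<4/3$. Along
an infinite sequence of values of $n$,
$$
N_d(n,c)\ge n^{\left(1+(1-3c/4)(d/2-1)-o(1)\right)n} .
$$
\end{proposition}
\begin{proof}
For infinitely many $m$, there is a connected $d$-regular graph $X$ on $m$
vertices whose girth is at least $\frac43\log_qm-\log_q4$ \cite{LPS}. Let
$n=km$ be the largest multiple of $m$ for which $c\log_qn$ does not exceed
this bound. Then $k=n^{1-3c/4+o(1)}$, and every $k$-sheeted covering of
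$X$ has girth at least $c\log_qn$.

The number of graphs on $[n]$ equipped with a covering map to $X$ is
$n!\,(k!)^{(d/2-1)m}$. Such a graph has at most $k$ components, so it
admits at most $m^kd^n=e^{O(n)}$ covering maps to $X$. The result follows
from Stirling's formula.
\end{proof}

\end{document}
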